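\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}

\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathrm{E}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ev}[1]{\langle #1\rangle}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\title{Bounded Independence Suffices for Monotone Circuits:\\
Backwards Analysis with Polylogarithmic Entropy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Backwards analysis bounds the expected cost of an incremental algorithm whose
insertion order is uniformly random. Knudsen and Thorup proved that an order
supporting such bounds for all cost functions needs linear entropy. They left
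open whether $o(n)$ random bits suffice even for the sample in the minimum
spanning tree algorithm of Karger, Klein, and Tarjan.

We show that polylogarithmic entropy suffices whenever the costs are defined by
monotone circuits of polynomial size. Our main theorem concerns an arbitrary
monotone circuit with $n$ inputs and $s$ gates, of any depth. Up to an error
$\delta$, its acceptance probability on a $k$-wise independent sample of rate
$p$ lies between its acceptance probabilities on fully independent samples of
rates $(1-\eps)p$ and $(1+\eps)p$, where
$k=O(\eps^{-4}\log^4(s/\delta)\log n)$. Hence sorting by a random polynomial of
polylogarithmic degree preserves all these expected costs within a factor
$1\pm\eps$.

For monotone formulas and for undirected connectivity,
$k=O(\eps^{-1}\log(s/\delta))$ is enough. In particular, the
Karger--Klein--Tarjan sampling lemma holds within a factor $1+\eps$ under
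$O(\eps^{-1}\log n)$-wise independence, and logarithmic independence is
necessary. This answers the question of Knudsen and Thorup.
\end{abstract}

\section{Introduction}

A randomized algorithm is usually analyzed with fully independent random
choices and then run with a short seed. The standard bridge between the two is
$k$-wise independence \cite{WC81}, which costs only the coefficients of a random
polynomial of degree less than $k$. If the analysis looks at $k$ choices at a
time, nothing more needs to be proved. Many analyses, however, ask global
questions of the random choices, such as whether the sampled edges connect two
vertices. Then one normally has to find a new analysis or change the algorithm.

This paper gives a general theorem for such questions. It applies whenever the
question can be answered by a small monotone circuit, and its price is a change
of the sampling rate by a factor $1\pm\eps$. For backwards analysis this price
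turns out to be negligible.

\subsection{Backwards analysis and monotone costs}

We use the model of Knudsen and Thorup \cite{KT17}. The elements of
$[n]=\{1,\dots,n\}$ are inserted in the order given by a permutation
$\pi\in S_n$. Inserting $e$ costs $c(e,Y)$ if the resulting set is $Y$, so the
total cost is
\[
 c(\pi)=\sum_{j=1}^n c\bigl(\pi(j),\pi([j])\bigr).
\]
Suppose that the average of $c(e,Y)$ over $e\in Y$ is at most $c_j$ whenever
$|Y|=j$. Backwards analysis \cite{Sei93} concludes that
$\E[c(\pi)]\le\sum_j c_j$ for uniform $\pi$. Knudsen and Thorup asked for one
distribution, with a short seed, that keeps this conclusion within a factor
$\alpha$ for every cost function. They proved that it must have entropy
$\Omega(n/\alpha)$.

Their hard cost function is built from a table of the distribution. The costs
in the classical applications have more structure. One pays for an object when
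the last of its few defining elements arrives, unless the elements already
present have made it unnecessary. An unnecessary object stays unnecessary as
more elements arrive.

\begin{definition}
A \emph{configuration} is a triple $(e,D,K)$, where $e\in D\subseteq[n]$ and
$K$ is a monotone circuit on subsets of $[n]$. Its cost function is $1$ at
$(e,Y)$ if $D\subseteq Y$ and $K(Y)=0$, and is $0$ everywhere else. A cost
function is \emph{$(b,s)$-monotone} if it is a nonnegative linear combination
of cost functions of configurations with $|D|\le b$ and $K$ of size at most $s$.
\end{definition}

For the number of Delaunay triangles created by a point, $D$ is a triangle and
$K$ is the disjunction of the points inside its circumcircle. For the number of
changes to an incremental minimum spanning forest, $D=\{e\}$ and $K$ tests
whether lighter edges connect the ends of $e$. The circuit $K$ may also test
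directed reachability, membership in a core of a graph, or derivability from a
list of Horn rules. Neither the number of configurations nor their weights are
restricted.

\subsection{Results}

Let $\mu_p$ be the distribution that includes each element of $[n]$
independently with probability $p$, and let $\mu_p(C)$ be the probability that
a Boolean function $C$ accepts such a set. We read $\mu_p$ as $\mu_1$ when
$p>1$. A random set $X\subseteq[n]$ is a \emph{$k$-wise independent $p$-sample}
if its restriction to any set of at most $k$ elements is distributed as under
$\mu_p$. In all our theorems, $n,s\ge2$, $0<p<1$, and $0<\eps,\delta\le1/2$.
Our main result is the following.

\begin{theorem}\label{thm:main}
There is $k=O(\eps^{-4}\log^4(s/\delta)\log n)$ such that every $k$-wise
independent $p$-sample $X\subseteq[n]$ and every monotone circuit $C$ of size
at most $s$ satisfy
\begin{equation}\label{eq:main}
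 \mu_{(1-\eps)p}(C)-\delta\;\le\;\Pr[C(X)=1]\;\le\;\mu_{(1+\eps)p}(C)+\delta .
\end{equation}
\end{theorem}

The bound on $k$ depends neither on $p$ nor on the depth of $C$. The slack in
the rate cannot be dropped, since without it even majority requires $k$ to be
polynomial in $1/\delta$ \cite{BGP12}. By enumerating seeds we also get an
unconditional derandomization: monotone circuits with
$\mu_{1/2-\eps}(C)\ge2/3$ can be told from those with
$\mu_{1/2+\eps}(C)\le1/3$ in deterministic time
$\exp((\eps^{-1}\log s)^{O(1)})$.

For permutations, the slack in the rate becomes a factor in the expected cost.

\begin{theorem}\label{thm:perm}
For every $b\ge1$ there is $k=O((b/\eps)^4\log^4(sn^b/\eps)\log n)$ with the
following property. Let $\phi:[n]\to[R]$ have uniform $k$-wise independent
values, where $R\ge8n^{b+2}/\eps$. Let $\pi$ list $[n]$ by increasing $\phi$,
breaking ties arbitrarily. Then every $(b,s)$-monotone cost function $c$
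satisfies
\[
 \E[c(\pi)]=(1\pm\eps)\,\E_{\sigma\sim\U(S_n)}[c(\sigma)] .
\]
\end{theorem}

Here $\U(S_n)$ is the uniform distribution. Thus every bound that backwards
analysis gives for these costs holds within a factor $1+\eps$. For constant $b$
and $\eps$ and polynomial $s$, a random polynomial with $O(\log^6n)$ bits serves
as $\phi$. In Section~\ref{sec:lower} we show that the guarantee of
Theorem~\ref{thm:perm} requires entropy $\Omega(\min\{\log(s/n),n\})$. For
$n^2\le s\le2^n$, the optimal entropy is therefore attained up to a polynomial.

For a smaller class of tests we get a linear dependence on $\log s$. The class
is that of real monotone span programs \cite{KW93} with bounded witnesses.

\begin{definition}
A \emph{span certificate of size $s$} for a monotone function $C$ consists of
elements $i_1,\dots,i_s\in[n]$ and functions $a_j,h_j$ from subsets of $[n]$ to
$[-1,1]$, such that $a_j(x)=0$ if $i_j\notin x$, $h_j(y)=0$ if $i_j\in y$, and
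\[
 \sum_{j=1}^s a_j(x)h_j(y)=1\qquad\text{whenever $C(x)=1$ and $C(y)=0$.}
\]
\end{definition}

\begin{theorem}\label{thm:span}
If $C$ has a span certificate of size at most $s$, then \eqref{eq:main} holds
with $k=O(\eps^{-1}\log(s/\delta))$. This applies to monotone formulas of size
$s$, and to the connectivity of two given vertices in a subgraph of an
undirected graph with $s$ edges.
\end{theorem}

Theorem~\ref{thm:main} does not follow by unfolding the circuit, because
monotone formulas can be exponentially larger than monotone circuits
\cite{RM99}. We leave open whether a linear dependence on $\log s$ holds for
all monotone circuits.

\subsection{Comparison with earlier work on bounded independence}

When $K$ is a disjunction and $b$ is constant, Mulmuley \cite{Mul96} showed that
constant independence preserves the expected cost up to a constant factor. The
case $b=1$ is approximate minwise independence \cite{BCFM00}, for which
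$O(\log(1/\eps))$-wise independence suffices \cite{Ind01}. These bounds on $k$
are better than ours, but they cover only disjunctions. As noted in
\cite{KT17}, any limited class of costs can also be handled by a stored table of
truly random permutations. That gives no explicit generator.

Bazzi \cite{Baz09} and Braverman \cite{Bra10} proved that polylogarithmic
independence fools circuits of constant depth. They allow negations and need no
slack in the rate, but the exponent grows with the depth, and the bound is
trivial at logarithmic depth.

For unbounded depth, the closest results that we know come from monotone
circuit lower bounds. Harnik and Raz \cite{HR00} and Cavalar, Kumar, and
Rossman \cite{CKR20} apply Razborov's approximation method \cite{Raz85} to
positive inputs generated with bounded independence. Their arguments give
comparisons like the right-hand inequality of \eqref{eq:main}, with the
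independent sample denser by a factor of order $\log s$ or more. We reduce this
factor to $1+\eps$. We also obtain the left-hand inequality at every rate, and
it is this inequality that bounds costs from above.

For graphs, Alon and Nussboim \cite{AN08} studied $k$-wise independent subgraphs
of the complete graph, and Doron, Murtagh, Vadhan, and Zuckerman \cite{DMVZ20}
studied spectral sparsification. Putterman, Vadhan, and Zaripov \cite{PVZ26}
recently asked which combinatorial properties of general graphs survive
sampling with bounded independence. They showed that $O(\log m)$-wise
independence at rate $1/2$ preserves connectivity if the minimum cut is a large
multiple of $\log m$. Theorem~\ref{thm:main} covers every host graph, every
rate, and every property with small monotone circuits.

Our proof borrows from several places. It follows Razborov in replacing the
gates by approximators one at a time. Lemma~\ref{lem:prune} is a removal
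statement in the spirit of Friedgut and Regev \cite{FR18}, whose tower-type
bounds would be too weak here. We prove it through convexity of entropy along a
Schr\"odinger bridge, a method developed by L\'eonard \cite{Leo17}, Hillion
\cite{Hil14}, Conforti \cite{Con19}, and Samson \cite{Sam22}. The two nested
degrees in Lemma~\ref{lem:mult} follow an idea of Braverman \cite{Bra10}. All
the statements we need from these methods are proved below.

\subsection{The sample in the Karger--Klein--Tarjan algorithm}

Let $G$ be a simple graph with $n$ vertices, $m$ edges, and distinct edge
weights. The algorithm of Karger, Klein, and Tarjan \cite{KKT95} samples a set
$X$ of edges and keeps only the \emph{light} edges of $G$: those whose ends are
not connected by strictly lighter edges of $X$. Their sampling lemma says that
an independent $p$-sample leaves at most $n/p$ light edges in expectation, and
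Chan \cite{Cha98} gave a proof by backwards analysis. Knudsen and Thorup asked
whether $X$ can be generated from $o(n)$ bits.

Pettie and Ramachandran \cite{PR08} save random bits by changing the algorithm.
A version of the lemma with logarithmic independence and a polylogarithmic loss
in the number of light edges appears in work on distributed algorithms
\cite{PS16}; see also \cite{Now18}. We recover the original bound, including
its leading constant.

\begin{corollary}\label{cor:kkt}
There is $k=O(\eps^{-1}\log n)$ such that every $k$-wise independent $p$-sample
of the edges leaves at most $(1+\eps)n/p$ light edges in expectation.
\end{corollary}

For $p=1/2$ and constant $\eps$ this takes $O(\log^2n)$ random bits.
Proposition~\ref{prop:girth} shows that $k=\Omega(\log n)$ is needed for any
constant factor.

\section{Preliminaries}

We identify subsets of $[n]$ with vectors in $\{0,1\}^n$, and write $x+i$ and
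$x-i$ for adding and removing an element. A \emph{downset} is a family closed
under taking subsets. The gates of a monotone circuit are inputs, constants,
and ANDs and ORs of two earlier gates. Its size is the number of gates. Entropy
$\mathrm H$ and relative entropy $\KL$ use natural logarithms.

A function $F:\{0,1\}^n\to\mathbb R$ has the Fourier expansion
$F=\sum_S\widehat F(S)\chi_S$ under $\mu_p$, where
$\chi_S=\prod_{i\in S}(x_i-p)/\sqrt{p(1-p)}$. We write $F^{\le d}$ and $F^{>d}$
for the parts with $|S|\le d$ and $|S|>d$, and $\|F\|$ for the norm in
$L^2(\mu_p)$. If $X$ is a $k$-wise independent $p$-sample and $P$ has degree at
most $k/2$, then
\begin{equation}\label{eq:moments}
 \E[P(X)]=\E_{\mu_p}[P],\qquad \E[P(X)^2]=\|P\|^2,\qquad \E|P(X)|\le\|P\|.
\end{equation}

The \emph{sprinkling operator} is $T_tF(x)=\E_{Q\sim\mu_t}[F(x\cup Q)]$. If $F$
vanishes outside a downset $M$, then so does $T_tF$. Moreover $T_t\one_M(x)$ is
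nonincreasing in both $x$ and $t$.

We call rates $0<p<q<1$ \emph{$\eps$-separated} if
$q-p\ge\eps\min\{q,1-p\}$. This implies $q-p\ge\eps p(1-p)$. For
Theorems~\ref{thm:main} and~\ref{thm:span} it suffices to prove
\begin{equation}\label{eq:goal}
 \Pr[C(X)=1]\le\mu_q(C)+\delta\qquad\text{for all $\eps$-separated $p,q$.}
\end{equation}
Indeed, the upper bound in \eqref{eq:main} is trivial if $(1+\eps)p\ge1$, and
otherwise $p$ and $(1+\eps)p$ are $(\eps/2)$-separated. For the lower bound,
apply \eqref{eq:goal} to the dual function $x\mapsto1-C([n]\setminus x)$, the
sample $[n]\setminus X$, and the $\eps$-separated rates $1-p$ and
$1-(1-\eps)p$. Dualizing preserves circuit size. It also preserves span
certificates, with the roles of $a_j$ and $h_j$ exchanged.

\section{Truncated Evaluation}\label{sec:trunc}

Fix a degree $d$ and a $k$-wise independent $p$-sample $X$ with $k\ge2d$. The
\emph{truncated evaluation} of $F$ is the random variable
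\[
 \ev F=F^{\le d}(X).
\]
It is linear in $F$. It need not be close to $F(X)$, but its first two moments
are known from \eqref{eq:moments}. We will bound the probability of an event by
showing that a suitable $\ev v$ nearly vanishes on it.

\begin{lemma}\label{lem:last}
Let $B$ be a family of subsets of $[n]$ and let $v=T_t\one_B$. If an event
$\mathcal E$ satisfies $\E[\one_{\mathcal E}|\ev v|]\le\eta$, then
$\Pr[\mathcal E]\le1-\mu_{p+t(1-p)}(B)+2\eta$.
\end{lemma}
\begin{proof}
Let $\nu=\mu_{p+t(1-p)}(B)=\E_{\mu_p}[v]$. Then $\E\ev v=\nu$, and
$\E[\ev v^2]\le\|v\|^2\le\nu$ because $0\le v\le1$. By Cauchy--Schwarz,
\[
 \nu\le\eta+\sqrt{(1-\Pr[\mathcal E])\,\nu}
 \le\eta+\tfrac12(1-\Pr[\mathcal E]+\nu).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:span}]
We prove \eqref{eq:goal}. Let $t=(q-p)/(1-p)$,
$d=\lceil2\eps^{-1}\ln(2s/\delta)\rceil$, and $k=2d+2$. Since
$T_t(x_i-q)=(1-t)(x_i-p)$, the operator $T_t$ maps the character of $S$ under
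$\mu_q$ to $\rho^{|S|}\chi_S$, where
\[
 \rho^2=\frac pq\cdot\frac{1-q}{1-p}
 =\Bigl(1-\frac{q-p}q\Bigr)\Bigl(1-\frac{q-p}{1-p}\Bigr)\le1-\eps .
\]
Hence $\|(T_th)^{>d}\|\le\rho^d\le\delta/(2s)$ whenever $|h|\le1$.

Let $B=C^{-1}(0)$, $v=T_t\one_B$, and $v_j=T_t(h_j\one_B)$. The function
$x_{i_j}v_j$ is identically zero, so \eqref{eq:moments} gives
\[
 \E|X_{i_j}\ev{v_j}|\le\|x_{i_j}v_j^{\le d}\|=\|x_{i_j}v_j^{>d}\|
 \le\delta/(2s).
\]
If $C(X)=1$, then $\one_B=\sum_ja_j(X)\,h_j\one_B$ as functions. By linearity
$\ev v=\sum_ja_j(X)\ev{v_j}$, and so $|\ev v|\le\sum_j|X_{i_j}\ev{v_j}|$.
Lemma~\ref{lem:last}, applied to the event $C(X)=1$ with $\eta=\delta/2$, gives
\eqref{eq:goal}.

It remains to give the two certificates. For a formula, follow the
Karchmer--Wigderson walk \cite{KW90} from the output. At an OR go to the first
child that accepts $x$, and at an AND go to the first child that rejects $y$.
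The walk ends at a leaf $j$ that reads an element $i_j\in x\setminus y$. It ends
at this leaf exactly when a condition on $x$ and a condition on $y$ both hold.
Let $a_j$ and $h_j$ be their indicators, including the requirements $i_j\in x$
and $i_j\notin y$.

For the connectivity of vertices $u$ and $u'$, orient the edges arbitrarily and
use one term for each edge $e$. If $x$ connects the two vertices, fix a simple
path from $u$ to $u'$ in $x$. Let $a_e(x)$ be $1$ or $-1$ if the path uses $e$
forwards or backwards, and $0$ in all other cases. Let $U$ be the component of
$u$ in $y$, and let
$h_e(y)=\one_U(\text{tail of }e)-\one_U(\text{head of }e)$, which is zero for
$e\in y$. The sum telescopes to $\one_U(u)-\one_U(u')=1$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:kkt}]
Let $K_e$ test whether the sampled edges lighter than $e$ connect the ends of
$e$, and let $p'=(1-\eps/2)p$. The edge $e$ is in the minimum spanning forest of
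the sample exactly when it is sampled and $K_e=0$. Under $\mu_{p'}$ these two
events are independent, so $p'\sum_e(1-\mu_{p'}(K_e))\le n-1$.
Theorem~\ref{thm:span} with $\delta=n^{-2}$ now gives
\[
 \sum_e\Pr[K_e(X)=0]\le\frac{n-1}{p'}+1\le\frac{(1+\eps)n}p.\qedhere
\]
\end{proof}

\section{Pruning a Downset}\label{sec:prune}

For the rest of the proof of Theorem~\ref{thm:main}, fix $\eps$-separated rates
$p,q$ and an even integer $L\ge2$. Put
\[
 \Delta=q-p,\qquad\lambda=\frac{\eps^2}{100L},\qquad t=\lambda p .
\]
A member $x$ of a downset $M$ is \emph{fragile in $M$} if $T_t\one_M(x)<1/2$,
that is, if sprinkling is likely to push it out of $M$. The next lemma removes
almost all fragile sets as measured at rate $p$, while losing almost nothing as
measured at rate $q$.

\begin{lemma}\label{lem:prune}
Every downset $M$ contains a downset $N$ such that
\[
 \mu_q(M\setminus N)\le e^{-L}\qquad\text{and}\qquad
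 \mu_p(\{x\in N: x\text{ is fragile in }M\})\le e^{-L}.
\]
\end{lemma}

The idea is as follows. If there is no such $N$, we construct a random set that
grows from rate $p$ to rate $q$, is fragile at all times, and has relative
entropy $O(L)$ at both ends. Convexity of entropy shows that its growth stays
close to independent sprinkling. But independent sprinkling leaves $M$ quickly.

\begin{proof}
Let $Z$ be the family of fragile sets. A member of $M$ that contains a member of
$Z$ is itself in $Z$. In particular,
\begin{equation}\label{eq:convex}
 x\subseteq w\subseteq y\text{ and }x,y\in Z\quad\Longrightarrow\quad w\in Z.
\end{equation}

\smallskip\noindent\textbf{Step 1: a flow.}
Let $\Gamma=\{(x,y)\in Z\times Z:x\subseteq y\}$. View $\Gamma$ as a bipartite
graph with capacity $\mu_p(x)$ on each left vertex and $\mu_q(y)$ on each right
vertex. Suppose first that its maximum flow is at most $e^{-L}$. By the max-flow
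min-cut theorem there are $Z_0,Z_1\subseteq Z$ with
$\mu_p(Z_0)+\mu_q(Z_1)\le e^{-L}$, such that every $(x,y)\in\Gamma$ has
$x\in Z_0$ or $y\in Z_1$. Let $N$ consist of the members of $M$ that contain no
member of $Z\setminus Z_0$. Then $N$ is a downset, $M\setminus N\subseteq Z_1$,
and $N\cap Z\subseteq Z_0$, as required.

Otherwise, normalizing the flow gives a distribution on $\Gamma$ whose marginals
are at most $e^L\mu_p$ and $e^L\mu_q$ pointwise. We show that this is
impossible.

\smallskip\noindent\textbf{Step 2: a coupling of product form.}
Among the distributions $\omega$ on $\Gamma$, with marginals $\omega_0$ and
$\omega_1$, choose one that minimizes
\[
 \KL(\omega_0\,\|\,\mu_p)+\KL(\omega_1\,\|\,\mu_q)-\mathrm H(\omega)/|\Gamma| .
\]
Comparing with the normalized flow, the two relative entropies sum to at most
$2L+1\le3L$. The minimizer has full support. If it did not, mixing in the
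uniform distribution with a small weight $\xi$ would raise the entropy by
$\Omega(\xi\ln(1/\xi))$, and the convex $\KL$ terms by only $O(\xi)$. The
Lagrange conditions therefore express $\ln\omega(x,y)$ as a function of $x$ plus
a function of $y$. So $\omega(x,y)=a_0(x)a_1(y)$ on $\Gamma$, with $a_0$ and
$a_1$ positive on $Z$.

Draw $(x,y)$ from $\omega$, and give each element of $y\setminus x$ an
independent uniform time in $[0,1]$. Let $W_\theta$ consist of $x$ and the
elements with time at most $\theta$. By \eqref{eq:convex}, $W_\theta\in Z$ for
all $\theta$. We have $\Pr[W_\theta=w]=g_\theta(w)h_\theta(w)$, where
\[
 g_\theta(w)=\sum_{x\in Z,\;x\subseteq w}a_0(x)\,\theta^{|w\setminus x|},\qquad
 h_\theta(w)=\sum_{y\in Z,\;y\supseteq w}a_1(y)\,(1-\theta)^{|y\setminus w|}.
\]
Put $p_\theta=p+\theta\Delta$, and let $\Phi(\theta)$ be the relative entropy of
the law of $W_\theta$ with respect to $\mu_{p_\theta}$. Then $\Phi$ is
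continuous and nonnegative on $[0,1]$, and $\Phi(0),\Phi(1)\le3L$.

\smallskip\noindent\textbf{Step 3: convexity.}
Let $0<\theta<1$. We drop the subscript on $g$ and $h$, use primes for
derivatives in $\theta$, and take expectations over $w=W_\theta$. Both $g$ and
$h$ are positive on $Z$, and
\begin{equation}\label{eq:ode}
 g'(w)=\sum_{i\in w}g(w-i),\qquad h'(w)=-\sum_{i\notin w}h(w+i).
\end{equation}
Thus probability moves from $w$ to $w+i$ at rate $g(w)h(w+i)$. By
\eqref{eq:convex}, this rate is positive exactly when both sets are in $Z$. For
$w\in Z$ define
\[
 f_i(w)=\frac{h(w+i)}{h(w)}\quad(i\notin w),\qquad
 \bar f_i(w)=\frac{g(w-i)}{g(w)}\quad(i\in w),
\]
and let $f_i$ and $\bar f_i$ be zero in the remaining cases. The mean size
$z=\E|W_\theta|$ is affine in $\theta$, and its slope is
$V=\E\sum_if_i=\E\sum_i\bar f_i$. Put $A=\E\ln h$ and $\bar A=\E\ln g$. By
\eqref{eq:ode},
\begin{equation}\label{eq:first}
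 A'=\sum_i\E[f_i\ln f_i]-V,\qquad
 \bar A'=-\sum_i\E[\bar f_i\ln\bar f_i]+V .
\end{equation}

For $\alpha\ge0$ and $\beta>0$, let
$\ell(\alpha,\beta)=\alpha\ln(\alpha/\beta)-\alpha+\beta$. Then
$0\le\ell(\alpha,\beta)\le(\alpha-\beta)^2/\beta$. Fix $i$, and let
$h_i(w)=h(w+i)$ if $i\notin w$ and $h_i(w)=0$ otherwise. This function satisfies
the same equation \eqref{eq:ode} as $h$. The family
$Z^i=\{w\in Z:i\notin w,\ w+i\in Z\}$ is the support of $f_i$, and
$\E[f_i\ln f_i]=\sum_{w\in Z^i}g\,h_i\ln(h_i/h)$. Hence
\begin{align*}
 \E[f_i\ln f_i]'
 &=\sum_{w\in Z^i}\bigl(g'h_i\ln f_i+g\,h_i'\,(1+\ln f_i)-g\,f_i\,h'\bigr)\\
 &=\sum_{w\in Z^i}\ \sum_{l\notin w,\;w+l\in Z}
   g(w)h(w+l)\;\ell\bigl(f_i(w+l),f_i(w)\bigr).
\end{align*}
In the second line we inserted \eqref{eq:ode} and grouped the terms by the pair
$(w,w+l)$. For the first term we used that $w+l\in Z^i$ and $g(w)>0$ imply
$w\in Z^i$, by \eqref{eq:convex}. Every summand is nonnegative, and the one with
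$l=i$ equals $g(w)h(w)f_i(w)^2$. Complementing all sets and reversing time
exchanges $g$ and $h$, so we obtain both
\begin{equation}\label{eq:second}
 A''\ge\E\sum_if_i^2\qquad\text{and}\qquad\bar A''\ge\E\sum_i\bar f_i^{\,2}.
\end{equation}

Now split $\Phi=\Psi+\bar\Psi$, where
\[
 \Psi=A-(n-z)\ln(1-p_\theta)-z\ln\Delta,\qquad
 \bar\Psi=\bar A-z\ln p_\theta+z\ln\Delta .
\]
Let $r=\Delta/(1-p_\theta)$ and $\bar r=\Delta/p_\theta$. From \eqref{eq:first}
we get $\Psi'=I$ and $\bar\Psi'=-\bar I$, where
\[
 I=\E\sum_{i\notin w}\ell(f_i,r),\qquad
 \bar I=\E\sum_{i\in w}\ell(\bar f_i,\bar r).
\]
From \eqref{eq:second} we get
\begin{align*}
 \Phi''&=A''-2Vr+(n-z)r^2+\bar A''-2V\bar r+z\bar r^2\\
 &\ge\E\sum_{i\notin w}(f_i-r)^2+\E\sum_{i\in w}(\bar f_i-\bar r)^2
 \;\ge\;rI+\bar r\bar I\;\ge\;\eps\min\{I,\bar I\}.
\end{align*}
The last step holds because separation gives $\max\{r,\bar r\}\ge\eps$. In
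particular $\Phi$ is convex. So $0\le\Phi\le3L$ on $[0,1]$, and
$|\Phi'|\le9L$ on $[1/3,2/3]$. Since $\Phi'=I-\bar I$, we have
$\Psi'=I\le\Phi''/\eps+|\Phi'|$. Integration gives
\begin{equation}\label{eq:budget}
 \Psi(2/3)-\Psi(1/3)\le18L/\eps+3L\le21L/\eps .
\end{equation}

\smallskip\noindent\textbf{Step 4: fragility.}
Cut $[1/3,2/3]$ into $J=\lceil31L/\eps\rceil\le32L/\eps$ equal intervals, and
let $[\theta,\zeta]$ be one of them. Given $W_\theta=w$, the law of $W_\zeta$ on
the supersets $y$ of $w$ is
\[
 P_w(y)=(\zeta-\theta)^{|y\setminus w|}\,h_\zeta(y)/h_\theta(w).
\]
Sprinkling $w$ at rate $\tau=(\zeta-\theta)\Delta/(1-p_\theta)$ gives instead
the law
\[
 Q_w(y)=\bigl((\zeta-\theta)\Delta\bigr)^{|y\setminus w|}\,
 (1-p_\zeta)^{n-|y|}/(1-p_\theta)^{n-|w|}.
\]
Taking the expected logarithm of the ratio, we find
$\E[\KL(P_w\,\|\,Q_w)]=\Psi(\zeta)-\Psi(\theta)$. We have
$\tau\ge\Delta/(3J(1-p))\ge\eps^2p/(96L)\ge t$, and $w$ is fragile, so
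$Q_w(M)<1/2$. On the other hand $P_w(M)=1$. Therefore
$\KL(P_w\,\|\,Q_w)\ge\ln2$. Summing over the intervals gives
$\Psi(2/3)-\Psi(1/3)\ge J\ln2>21L/\eps$, which contradicts \eqref{eq:budget}.
\end{proof}

\section{Single Batch Upper Bound}\label{sec:main}

We now prove Theorem~\ref{thm:main}. The argument of Section~\ref{sec:trunc}
fails for circuits because it adds up errors over all paths from the output to
an input. We need to reset the error at every gate. Pruning makes this possible.
It gives functions $u$ and $v$ such that, almost everywhere, $v=0$ or
$u\le1/2$. We show that truncated evaluation nearly respects products, and hence
respects this dichotomy. The rough bound $\ev u\ge3/4$ then forces $\ev v$ to be
exponentially small.

Keep the parameters of Section~\ref{sec:prune}. Call a function \emph{smooth} if
it equals $T_th$ for some $h$ with values in $[0,1]$. The following estimate is
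proved in the appendix.

\begin{lemma}\label{lem:tail}
A product $F$ of $j\ge1$ smooth functions satisfies
$\|F^{>d}\|\le e^{-\lambda d/(4j)}$ for all $d\ge0$.
\end{lemma}

From now on, truncated evaluation uses the degree $d$ given by
\[
 d_0=\lceil4L/\lambda\rceil,\qquad
 d=\bigl\lceil4L\bigl(L+d_0\ln(2n+1)\bigr)/\lambda\bigr\rceil,
\]
and $X$ is a $k$-wise independent $p$-sample with
$k=4d=O(\eps^{-4}L^4\log n)$.

\begin{lemma}\label{lem:mult}
If $F$ is smooth and $G$ is a product of at most $L-1$ smooth functions, then
\[
 \E\bigl|\ev F\ev G-\ev{FG}\bigr|\le4e^{-L}.
\]
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:tail}, $\|F^{>d_0}\|\le e^{-L}$, and both $\|G^{>d}\|$ and
$\|(FG)^{>d}\|$ are at most $e^{-L}(2n+1)^{-d_0}$. The term
$\widehat F(S)\chi_S$ is an alternating sum of $2^{|S|}$ conditional
expectations of $F$. So $|F^{\le d_0}|\le\sum_{j\le d_0}\binom nj2^j
\le(2n+1)^{d_0}$ pointwise. Also $|G|\le1$. The polynomial
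\[
 P=F^{\le d_0}G^{\le d}-(FG)^{\le d}
  =(FG)^{>d}-F^{\le d_0}G^{>d}-F^{>d_0}G
\]
thus has degree at most $2d$ and norm at most $3e^{-L}$. By \eqref{eq:moments},
$\E|P(X)|\le3e^{-L}$. Finally,
\[
 \ev F\ev G-\ev{FG}=P(X)+(F^{\le d}-F^{\le d_0})(X)\,G^{\le d}(X).
\]
By Cauchy--Schwarz and \eqref{eq:moments}, the last product has expected
absolute value at most $\|F^{>d_0}\|\,\|G\|\le e^{-L}$.
\end{proof}

\begin{lemma}\label{lem:gap}
Let $u$ and $v$ be smooth, with $\mu_p(v>0\text{ and }u>1/2)\le e^{-L}$. Then
\[
 \E\bigl[\one_{\ev u\ge3/4}\,|\ev v|\bigr]\le\eta,
 \qquad\text{where }\eta=4\,(2/3)^{L/2}.
\]
\end{lemma}
\begin{proof}
Let $z_j=\ev{u^jv}$ and $e_j=\ev u z_j-z_{j+1}$. If $\ev u\ge3/4$, then
$|z_j|\le\frac43(|z_{j+1}|+|e_j|)$ for all $j$, and hence
\[
 |\ev v|=|z_0|\le(4/3)^{L/2}\Bigl(|z_{L/2}|+\sum_{j<L/2}|e_j|\Bigr).
\]
The hypothesis gives $\E|z_{L/2}|\le\|u^{L/2}v\|\le2^{-L/2}+e^{-L/2}$.
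Lemma~\ref{lem:mult} gives $\sum_{j<L/2}\E|e_j|\le2Le^{-L}\le2\cdot2^{-L/2}$.
So the expression in parentheses has expectation at most $4\cdot2^{-L/2}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We prove \eqref{eq:goal}. Let $L$ be the least positive even integer with
$11s\eta\le\delta$. Then $L=O(\log(s/\delta))$, so $k$ is as claimed.

We assign downsets $N_g\subseteq M_g$ to the gates $g$ in topological order. Let
\[
 M_g=\begin{cases}
 g^{-1}(0)&\text{if $g$ is an input or a constant,}\\
 N_a\cup N_b&\text{if $g=a\wedge b$,}\\
 N_a\cap N_b&\text{if $g=a\vee b$,}
 \end{cases}
\]
and obtain $N_g$ from $M_g$ by Lemma~\ref{lem:prune}. If a set $y$ lies in none
of the families $M_g\setminus N_g$, then by induction $y\in N_g$ for every gate
$g$ that rejects $y$. So the output gate $o$ satisfies
\begin{equation}\label{eq:negative}
 \mu_q(N_o)\ge1-\mu_q(C)-se^{-L}.
\end{equation}

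Let $u_g=T_t(1-\one_{M_g})$, and call $g$ \emph{lit} if $\ev{u_g}\ge3/4$.
Consider any fixed family $B\subseteq N_g$. The function $T_t\one_B$ vanishes
outside $N_g$, and a member of $N_g$ has $u_g>1/2$ only if it is fragile in
$M_g$. Lemmas~\ref{lem:prune} and~\ref{lem:gap} therefore give
\begin{equation}\label{eq:lit}
 \E\bigl[\one_{g\text{ lit}}\,|\ev{T_t\one_B}|\bigr]\le\eta .
\end{equation}

We claim that, except with probability $8s\eta$, every gate that accepts $X$ is
lit. There are three cases.

\smallskip\noindent\textbf{Case (1)}: $g$ is an input or a constant. Then $u_g$
has degree at most one, so $\ev{u_g}=u_g(X)$. This equals $1$ if $g$ accepts
$X$.

\smallskip\noindent\textbf{Case (2)}: $g=a\wedge b$. By linearity,
$1-\ev{u_g}=\ev{T_t\one_{N_a}}+\ev{T_t\one_{N_b\setminus N_a}}$. Apply
\eqref{eq:lit} to $a$ and to $b$. By Markov's inequality, the probability that
both are lit while $g$ is not is at most $8\eta$.

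\smallskip\noindent\textbf{Case (3)}: $g=a\vee b$. Now
$1-\ev{u_g}=\ev{T_t\one_{N_a\cap N_b}}$, and \eqref{eq:lit} applies to either
child with $B=N_a\cap N_b$. The probability that some child is lit while $g$ is
not is at most $4\eta+4\eta$.

\smallskip
The claim follows by a union bound and induction over the gates. Hence
$\Pr[C(X)=1]\le\Pr[o\text{ lit}]+8s\eta$. Apply \eqref{eq:lit} and
Lemma~\ref{lem:last} with $B=N_o$. As $N_o$ is a downset and $p+t(1-p)\le q$,
we get $\Pr[o\text{ lit}]\le1-\mu_q(N_o)+2\eta$. Together with
\eqref{eq:negative} and $e^{-L}\le\eta$, this gives
\[
 \Pr[C(X)=1]\le\mu_q(C)+se^{-L}+2\eta+8s\eta\le\mu_q(C)+\delta.\qedhere
\]
\end{proof}

\section{Upper Bound for Permutations}

Once we fix the arrival time of an element, the elements that arrive before it
form a sample with bounded independence. Changing the rate of this sample is a
change of variables in an integral over the arrival time.

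\begin{proof}[Proof of Theorem~\ref{thm:perm}]
By linearity it suffices to treat one configuration $(e,D,K)$. Its total cost is
the indicator of the event that $e$ is the last element of $D$ and $K$ rejects
the prefix ending at $e$. Let $P$ be the probability of this event in a uniform
order. If $K(D)=1$, the event occurs in no order. Otherwise it occurs whenever
the order begins with the elements of $D$, with $e$ last among them. So we may
assume $P\ge n^{-b}$.

Let $\delta=\eps n^{-b}/8$ and $\eps'=\eps/(4b)$. Choose $k$ so that
$k-b\ge2$ suffices in Theorem~\ref{thm:main} for $\eps'$ and $\delta$. For the
analysis, put $\psi(i)=(\phi(i)-U_i)/R$, with independent uniform
$U_i\in(0,1)$. The values of $\psi$ are uniform in $(0,1)$ and $k$-wise
independent. They induce the order $\pi$ unless $\phi$ has a collision, which
has probability at most $n^2/R\le\delta$.

For $0\le\theta\le1$, let $\kappa(\theta)$ be the probability that
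$K(D\cup X)=0$ for a fully independent $\theta$-sample $X$ of
$[n]\setminus D$. Let $\kappa(\theta)=0$ for $\theta>1$. Generating a uniform
order from independent arrival times shows that
\[
 P=\int_0^\infty\theta^{|D|-1}\kappa(\theta)\,d\theta .
\]
Given $\psi(e)=\theta$, the other elements of $D$ precede $e$ with probability
$\theta^{|D|-1}$. Given all values of $\psi$ on $D$, the set
$X=\{i\notin D:\psi(i)<\theta\}$ is a $(k-b)$-wise independent $\theta$-sample.
By Theorem~\ref{thm:main}, the conditional probability that $K(D\cup X)=0$ lies
between $\kappa((1+\eps')\theta)-\delta$ and $\kappa((1-\eps')\theta)+\delta$.
Integrating over $\theta$, rescaling, and accounting for collisions, we get
\[
 (1+\eps')^{-b}P-2\delta\le\E[c(\pi)]\le(1-\eps')^{-b}P+2\delta .
\]
The theorem follows, since $(1+\eps')^{-b}\ge1-\eps/4$,
$(1-\eps')^{-b}\le1+\eps/2$, and $2\delta\le\eps P/4$.
\end{proof}

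If $R$ is a power of two, a random polynomial of degree less than $k$ over the
field with $R$ elements gives $\phi$ from $k\log_2R$ bits. If every $K$ has a
span certificate of size $s$, then so does $X\mapsto K(D\cup X)$, and we may use
Theorem~\ref{thm:span} in the proof. For constant $b$ and $\eps$, the seed then
has $O(\log(sn)\log n)$ bits.

\section{Lower Bounds}\label{sec:lower}

Monotonicity alone does not allow small entropy. The next bound follows the
approach of \cite{KT17} in building a cost function from the distribution. Its
benchmark is the true expected cost, as in Theorem~\ref{thm:perm}.

\begin{theorem}\label{thm:lower}
Let $\D$ be a distribution on $S_n$ such that
$\E_{\pi\sim\D}[c(\pi)]\le\alpha\,\E_{\sigma\sim\U(S_n)}[c(\sigma)]$ for every
$(1,s)$-monotone cost function $c$. Then
\[
 \mathrm H(\D)\ge\min\Bigl\{\frac12\ln\frac s{2n},\
 \frac{\lfloor n/2\rfloor}{6\alpha}-1\Bigr\}.
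\]
This holds even if only formulas are allowed in the configurations.
\end{theorem}
\begin{proof}
Let $H=\mathrm H(\D)$, and suppose that $2ne^{2H}\le s$. Let $\Pi$ be the set of
permutations of probability at least $e^{-2H}$. Then $|\Pi|\le e^{2H}$, and
$\Pi$ has probability at least $1/2$ by Markov's inequality. Let $K(Y)=0$ if and
only if $Y\subseteq\pi([\lfloor n/2\rfloor])$ for some $\pi\in\Pi$. This is a
conjunction of $|\Pi|$ disjunctions, and so a monotone formula of size at most
$2n|\Pi|\le s$. Let $c(e,Y)=1-K(Y)$.

Under $\D$ the expected cost is at least $\lfloor n/2\rfloor/2$. In a uniform
order it is at most
$\sum_{j\ge1}\min\{1,|\Pi|2^{-j}\}\le\log_2|\Pi|+2\le3H+2$. Hence
$\lfloor n/2\rfloor/2\le\alpha(3H+2)$, which gives the second term of the
minimum.
\end{proof}

For formulas of size $n^2\le s\le2^n$ and constant $b$ and $\eps$, our seed
length is therefore optimal within a factor $O(\log n)$. Finally, a standard
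random cut example shows that the independence in Corollary~\ref{cor:kkt} has
the right order.

\begin{proposition}\label{prop:girth}
For every $\alpha\ge1$ there are $\beta>0$ and arbitrarily large graphs in which
some $\lfloor\beta\log n\rfloor$-wise independent sample of rate $p=1/2$ leaves
more than $\alpha n/p$ light edges in expectation.
\end{proposition}
\begin{proof}
For every fixed degree there are arbitrarily large regular graphs of girth
$\Omega(\log n)$ \cite{ES63}. Take one with $m>4\alpha n$ edges. Give the
vertices independent uniform bits, and sample the edges whose ends have equal
bits. The edges of a forest are sampled independently, so the sample is $k$-wise
independent for every $k$ below the girth. Each unsampled edge joins two
different components of the sample and is therefore light. The expected number
of such edges is $m/2>\alpha n/p$.
\end{proof}

\section{Appendix}

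\begin{proof}[Proof of Lemma~\ref{lem:tail}]
For $J$ disjoint from $x$, let
$\partial_JF(x)=\sum_{I\subseteq J}(-1)^{|J\setminus I|}F(x\cup I)$. For
$\tau>0$ put
\[
 \mathcal N_\tau(F)=\max_x\sum_{J\cap x=\emptyset}\tau^{|J|}
 \bigl(\partial_JF(x)\bigr)^2 .
\]
We prove three facts about this quantity.

First, $\mathcal N_t(T_th)\le1$ if $|h|\le1$. Fix $x$, let $Q$ be an independent
$t$-sample of $[n]\setminus x$, and put
$c_J=\E[\partial_Jh(x\cup(Q\setminus J))]$. The function $Q\mapsto h(x\cup Q)$
has Fourier coefficients $(t(1-t))^{|J|/2}c_J$ under $\mu_t$, and their squares
sum to at most $1$. The alternating sum defining $\partial_JT_th(x)$ cancels
whenever $Q$ meets $J$, so $\partial_JT_th(x)=(1-t)^{|J|}c_J$. Thus
$t^{|J|}(\partial_JT_th(x))^2$ is at most the square of the coefficient of $J$.

Second,
$\mathcal N_{\tau/j}(F_1\cdots F_j)\le\prod_l\mathcal N_\tau(F_l)$. Applying the
rule $\partial_i(FG)(x)=\partial_iF(x)\,G(x+i)+F(x)\,\partial_iG(x)$ repeatedly
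gives
\[
 \partial_J(F_1\cdots F_j)(x)=\sum_{(J_1,\dots,J_j)}\ \prod_{l=1}^j
 \partial_{J_l}F_l(x\cup J_1\cup\dots\cup J_{l-1}).
\]
The sum is over the $j^{|J|}$ ordered partitions of $J$ into possibly empty
parts. By Cauchy--Schwarz,
\[
 \sum_{J\cap x=\emptyset}(\tau/j)^{|J|}\bigl(\partial_J(F_1\cdots F_j)(x)\bigr)^2
 \le\sum_{J_1,\dots,J_j}\ \prod_{l=1}^j\tau^{|J_l|}
 \bigl(\partial_{J_l}F_l(x\cup J_1\cup\dots\cup J_{l-1})\bigr)^2,
\]
where the sets $J_l$ are disjoint from each other and from $x$. Summing over
$J_j$, then over $J_{j-1}$, and so on, proves the claim.

Third, $\sum_S(1+\tau/p)^{|S|}\widehat F(S)^2\le\mathcal N_\tau(F)$. Indeed,
$\partial_JF=(p(1-p))^{-|J|/2}\sum_{S\supseteq J}\widehat F(S)\chi_{S\setminus J}$,
and the right-hand side does not depend on the coordinates in $J$. Hence
\[
 \E_{x\sim\mu_p}\bigl[\one_{J\cap x=\emptyset}\,(\partial_JF(x))^2\bigr]
 =p^{-|J|}\sum_{S\supseteq J}\widehat F(S)^2 .
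\]
Multiply by $\tau^{|J|}$ and sum over $J$.

Now let $F$ be a product of $j$ smooth functions. The first two facts give
$\mathcal N_{t/j}(F)\le1$. Since $t=\lambda p$ and $\lambda\le1$, the third
gives $\|F^{>d}\|^2\le(1+\lambda/j)^{-d}\le e^{-\lambda d/(2j)}$.
\end{proof}

\end{document}
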